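\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}
\title{Every large real algebraic number is a dynamical degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Algebraic Integers; Dynamical Degrees; Exceptional Hypersurfaces; Random Walks; Rational Mappings.}
\subjclass[2020]{37F80, 32H50, 14E05.}
\begin{abstract}
Let $\lambda _1(f),\ldots ,\lambda _N(f)$ denote the dynamical degrees of a dominant rational self-map $f$ of $\mathbb{P}^N$. These numbers were long expected to be algebraic integers, and the exceptions found so far are transcendental. We show that a dynamical degree can be algebraic without being an algebraic integer. In fact every real algebraic number $\beta \geq 6000$ equals $\lambda _{N-1}(f)$ for some $N$ and some $f$ defined over $\mathbb{Q}$. We also give an explicit map of $\mathbb{P}^3$ whose largest dynamical degree is $25/2$.
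\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a dominant rational self-map of the complex projective space $\mathbb{P}^N$. For $0\leq p\leq N$, let $\deg _p(f)$ be the degree of the strict preimage under $f$ of a general linear subspace of codimension $p$. The $p$-th dynamical degree of $f$ is
\begin{equation}
\lambda _p(f)=\lim _{n\rightarrow \infty}(\deg _p(f^n))^{1/n}.
\end{equation}
The limit exists and is invariant under birational conjugacy (\cite{RS}, \cite{DS}). The number $\lambda _1(f)$ is also called the degree complexity of $f$, and $\lambda _N(f)$ is the topological degree. The logarithm of the largest $\lambda _p(f)$ bounds the topological entropy from above \cite{DS}.

A basic problem is to decide which real numbers are dynamical degrees. If pullback on cohomology commutes with iteration on some smooth model, then $\lambda _p(f)$ is the spectral radius of an integer matrix. It is then a weak Perron number, that is, an algebraic integer $\geq 1$ with no conjugate of larger modulus. Bellon and Viallet \cite{BV} conjectured that $\lambda _1$ is always an algebraic integer. Integrality holds for birational surface maps \cite{DF}, for polynomial maps of the plane \cite{FJ}, for the degree complexity of the maps related to matrix inversion (\cite{BT}, \cite{Truong}), and for all the dynamical degrees of monomial maps (\cite{FW}, \cite{Lin}). Conversely, every weak Perron number is the first dynamical degree of a polynomial automorphism \cite{BvS}.

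The conjecture was disproved in \cite{BDJ} and \cite{BDJK}, where maps with transcendental $\lambda _1$ were constructed. This leaves the question of which algebraic numbers occur. Must an algebraic dynamical degree be a weak Perron number? Must a rational one be an integer? As far as we know, every algebraic value computed until now is a weak Perron number. The general results of \cite{Xie} and \cite{Hu} approximate $\lambda _p(f)$ and control the growth of $\deg _p(f^n)$, but they do not address this point. Our main result is that there is no arithmetic restriction.

\begin{theorem}
Let $\beta \geq 6000$ be a real algebraic number. Then there are an integer $N$ and a dominant rational self-map $f$ of $\mathbb{P}^N$, defined over $\mathbb{Q}$, such that $\lambda _{N-1}(f)=\beta$.
\label{TheoremMain}\end{theorem}

For example, $6000+\frac{1}{7}$ and $10^4-\sqrt{2}$ are dynamical degrees, and so are all large powers of any real algebraic number greater than $1$. We have not tried to optimize the constant $6000$. The dimension $N$ depends on $\beta$, but integrality fails already for $N=3$.

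\begin{theorem}
The map
\begin{equation}
g(x,y,t)=\left (x-y,\ \ t^6(y-1)^3(y+1)^2\Big (1-\frac{1}{x-y}\Big )^2,\ \ t-\frac{1}{x-y}\right )
\label{EquationMapg}\end{equation}
satisfies $\lambda _1(g)\leq 9$, $\lambda _2(g)=25/2$ and $\lambda _3(g)=5$.
\label{TheoremExample}\end{theorem}

By \cite{DN}, the product of $g$ with the identity of $\mathbb{P}^{N-3}$ has $p$-th dynamical degree $\max \{\lambda _j(g):0\leq j\leq 3,\ 0\leq p-j\leq N-3\}$. This gives the following.

\begin{corollary}
For each $N\geq 3$ there is a dominant rational self-map of $\mathbb{P}^N$ with $\lambda _p=25/2$ for all $2\leq p\leq N-1$.
\end{corollary}

Our maps are not invertible, and the proofs depend on this. We do not decide whether a non-integral algebraic value can occur for $p=1$, or for a birational map.

Let us compare our proofs with earlier ones. The strategy comes from Truong's work on symmetric matrices \cite{Truong}. There the degree complexity is found without proving algebraic stability. A hypersurface remains a hypersurface under iteration until it coincides with an exceptional one. The exceptional orbits that matter are then trapped in invariant divisors on which the map is explicit, and the remaining ones are set aside. We apply this scheme to the multivalued inverse of $f$, whose degree growth is measured by $\lambda _{N-1}(f)$. To pass from orbits to degrees we count the zeros and poles of a few functions, as in Halburd's method \cite{Halburd}. As in \cite{BDJ} and \cite{BDJK}, the outcome is a power series equation for the dynamical degree.

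The new feature is that a trapped orbit of the inverse branches, and performs a random walk. The power series is therefore built from hitting probabilities, and in our examples it takes algebraic values at algebraic points without being a rational function. It is known in combinatorics that algebraic generating functions can have non-integral growth rates (see \cite{BD}). To obtain a prescribed algebraic number, we construct a walk whose states are lattice points in a number field. This step is modeled on Lind's realization of Perron numbers by non-negative matrices \cite{Lind}.

The paper is arranged as follows. In Section 2 we express $\deg _{N-1}(f^n)$ in terms of valuations. In Section 3 we follow the exceptional hypersurfaces of $g^{-1}$ and prove Theorem \ref{TheoremExample}. In Section 4 we attach a map $f$ to a walk with finitely many internal states, and in Section 5 we compute $\lambda _{N-1}(f)$. In Section 6 we choose the walk and complete the proof of Theorem \ref{TheoremMain}.

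\section{Basic properties of backward orbits}

Let $f$ be a dominant rational self-map of $\mathbb{C}^N\subset \mathbb{P}^N$ of topological degree $d$. Let $\xi _0$ be a vector of $N$ independent variables. In an algebraic closure of $\mathbb{C}(\xi _0)$, choose vectors $\xi _1,\xi _2,\ldots$ with $f(\xi _{n+1})=\xi _n$, and put $K_n=\mathbb{C}(\xi _n)$. The coordinates of each $\xi _n$ are algebraically independent, and $K_{n+1}$ is an extension of $K_n$ of degree $d$.

A \emph{place} of $K_n$ is a valuation $v:K_n^*\rightarrow \mathbb{Q}$ whose restriction to $K_0$ is $\ord _V$ for some irreducible hypersurface $V\subset \mathbb{P}^N$. If $e$ and $r$ are the ramification index and the residue degree of $v$ over $K_0$, the \emph{mass} of $v$ is
$$m(v)=er\deg (V)/d^n.$$
The product $er$ is the degree of the corresponding extension of completions. So the masses of the extensions of $v$ to $K_{n+1}$ add up to $m(v)$. When $V$ is the hyperplane at infinity, we say that $v$ is \emph{at infinity}.

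An element $\varphi$ is \emph{integral} at $v$ if $v(\varphi )\geq 0$, and is a \emph{unit} if $v(\varphi )=0$. We write $\pol _v(\varphi )=\max \{0,-v(\varphi )\}$. For a vector, $\pol _v$ denotes the maximum over its coordinates. The height of an element or a vector $\varphi$ defined over $K_n$ is
$$h(\varphi )=\sum _vm(v)\pol _v(\varphi ),$$
where $v$ runs over the places of $K_n$. It does not change when $n$ is increased.

\begin{proposition}
a) For $\varphi \in K_n^*$ we have $\sum _vm(v)v(\varphi )=0$.

b) $\deg _{N-1}(f^n)=d^nh(\xi _n)$.

c) Suppose that $K_{n+1}=K_n(y)$, and that $y$ has minimal polynomial $P(Y)-\varphi$, where $P\in \mathbb{C}[Y]$ is monic and $\varphi \in K_n$. Let $v$ be a place of $K_n$ with $v(\varphi )>0$. If $j$ is a root of $P$ of multiplicity $\mu$, then the extensions $w$ of $v$ with $w(y-j)>0$ have total mass $(\mu /d)\,m(v)$. If $P$ has simple roots, then all extensions of $v$ are unramified.
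\label{PropositionBasic}\end{proposition}
\begin{proof}
Let $\pi :Z\rightarrow \mathbb{P}^N$ be the normalization of $\mathbb{P}^N$ in $K_n$, and let $H$ be the pullback to $Z$ of the hyperplane class. The places of $K_n$ correspond to the prime divisors $E$ of $Z$. We have $v=\ord _E/e$ and $E\cdot H^{N-1}=r\deg (V)$, so
$$m(v)v(\varphi )=d^{-n}\ord _E(\varphi )\,(E\cdot H^{N-1}).$$
Since a principal divisor has degree zero, a) follows.

The same formula gives $d^nh(\xi _n)=D\cdot H^{N-1}$, where $D$ is the smallest effective divisor bounding the poles of all coordinates of $\xi _n$. These coordinates and the constant $1$ define the birational map $\xi _n:Z\dashrightarrow \mathbb{P}^N$, by a subsystem of $|D|$ with no fixed component. Since $\pi$ is finite, the preimage $\pi ^{-1}(L)$ of a general line $L$ avoids the base locus of this system and the singular locus of $Z$. Hence $D\cdot H^{N-1}$ is the degree of the curve $\xi _n(\pi ^{-1}(L))$. This curve is the strict preimage of $L$ under $f^n$, which proves b).

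For c), the extensions $w$ correspond to the irreducible factors of $P(Y)-\varphi$ over the completion of $K_n$ at $v$. A factor of degree $\mu '$ gives an extension of mass $(\mu '/d)\,m(v)$. By Hensel's lemma, $P(Y)-\varphi$ is a product of monic polynomials, one for each root $j$, whose reductions are the $(Y-j)^{\mu}$. Both claims follow.
\end{proof}

Let $V\subset \mathbb{C}^N$ be an irreducible hypersurface, and let $k\leq n$. We say that a place $v$ of $K_n$ \emph{lies on $V$ at time $k$} if the valuation $F\mapsto v(F(\xi _k))$ is a positive multiple of $\ord _V$. In this case $\xi _k$ is integral, and $F(\xi _k)$ is a unit for every polynomial $F$ that does not vanish identically on $V$. Every place that is not at infinity lies on a hypersurface at time $0$.

\begin{lemma}
Let $G$ be a common denominator of the components of $f$. Suppose that $v$ lies on a hypersurface at time $k$, that $\xi _{k+1}$ is integral at $v$, and that $G(\xi _{k+1})$ is a unit. Then $v$ lies on a hypersurface at time $k+1$.
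\label{LemmaHypersurface}\end{lemma}
\begin{proof}
The polynomials $F$ with $v(F(\xi _{k+1}))>0$ form a prime ideal $\mathfrak{p}$. It is non-zero because $v$ is non-trivial. The field generated by the residues of the coordinates of $\xi _{k+1}$ contains the residues of the coordinates of $\xi _k=f(\xi _{k+1})$. So it has transcendence degree at least $N-1$, and $\mathfrak{p}$ is the ideal of a hypersurface. The localization at $\mathfrak{p}$ is a discrete valuation ring dominated by the valuation ring of $v$ in $K_{k+1}$. Hence the two rings are equal.
\end{proof}

We will also use Pringsheim's theorem: a power series with non-negative coefficients and radius of convergence $\rho \in (0,\infty )$ is singular at the point $\rho$.

\section{The dynamical degrees of the map $g$}

In this section $\xi _n=(x_n,y_n,t_n)$ and $P(Y)=(Y-1)^3(Y+1)^2$. The equation $g(\xi _{n+1})=\xi _n$ is equivalent to
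\begin{equation}
t_{n+1}=t_n+\frac{1}{x_n},\qquad P(y_{n+1})=\frac{y_nx_n^2}{t_{n+1}^6(x_n-1)^2},\qquad x_{n+1}=x_n+y_{n+1}.
\label{EquationInverseg}\end{equation}
The middle equation is irreducible over $K_n$, because its right side is $y_n$ times a non-zero element of $\mathbb{C}(x_n,t_n)$. Thus $g$ is dominant and $\lambda _3(g)=5$.

Consider the hypersurfaces
$$A=\{x=0\},\qquad B=\{xt+1=0\},\qquad C=\{x=1\}.$$
Suppose that $v$ lies on some other hypersurface at time $k$. Then $x_k$, $x_k-1$ and $t_{k+1}$ are units, and so $\xi _{k+1}$ is integral. Since $x_{k+1}-y_{k+1}=x_k$, Lemma \ref{LemmaHypersurface} shows that $v$ lies on a hypersurface at time $k+1$. Therefore a place that is not at infinity keeps lying on hypersurfaces until it first reaches $A$, $B$ or $C$.

Let $\mathcal{A}_k$, $\mathcal{B}_k$, $\mathcal{C}_k$ be the finite sets of places of $K_k$ for which this first happens at time $k$, on $A$, $B$, $C$ respectively. For $v$ in these three sets we put
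$$\kappa (v)=v(x_k),\qquad \kappa (v)=v(t_{k+1}),\qquad \kappa (v)=v(x_k-1),$$
respectively. Let $a_k$, $b_k$, $c_k$ be the sums of $m(v)\kappa (v)$ over $\mathcal{A}_k$, $\mathcal{B}_k$, $\mathcal{C}_k$.

\begin{proposition}
Let $v$ be a place of $K_n$, where $n\geq 1$. In i)--iii) assume that $j=n-k\geq 1$, and write $\kappa$ for the number attached to the restriction of $v$ to $K_k$.

i) Let $v$ extend a place of $\mathcal{A}_k$. Then $y_{k+1},\ldots ,y_n$ have residues $\epsilon _1,\ldots ,\epsilon _j\in \{1,-1\}$, and $v(t_n)=-\kappa$. Put $S_j=\epsilon _1+\cdots +\epsilon _j$. For $i\in \{0,1\}$, the number $v(x_n-i)$ is $\kappa$ if $S_j=i$, and is $0$ otherwise.

If the extensions of a given place of $\mathcal{A}_k$ are weighted by their masses, then the signs $\epsilon _1,\ldots ,\epsilon _j$ are independent, and each equals $1$ with probability $3/5$.

ii) Let $v$ extend a place of $\mathcal{B}_k$. Then $v(t_n)=\kappa$ and $v(x_n)=v(y_n)=-\nu _j\kappa$, where $\nu _j=\frac{3}{2}(1-5^{-j})$.

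iii) Let $v$ extend a place of $\mathcal{C}_k$. Then $v(t_n)=0$, $v(x_n)=-2\kappa /5$ and $v(y_n)=-2\kappa /5^j$.

iv) Let $v$ be at infinity. Then $v(t_n)=v(x_n)=-1$ and $v(y_n)=0$.
\label{PropositionOrbitsg}\end{proposition}
\begin{proof}
i) Put $S_0=0$. We show by induction on $j\geq 0$ that $y_{k+j}$ is integral and that
\begin{equation}
v(x_{k+j}-x_k-S_j)>\kappa .
\label{EquationWalk}\end{equation}
This is clear for $j=0$. Assume it for $0,\ldots ,j$. For $0\leq l\leq j$, the residue of $x_k/x_{k+l}$ is then $1$ if $S_l=0$, and $0$ otherwise. So the residue of
$$x_kt_{k+j+1}=x_kt_k+\sum _{l=0}^{j}x_k/x_{k+l}$$
is a positive integer, and $v(t_{k+j+1})=-\kappa$. By (\ref{EquationWalk}) we also have $v(x_{k+j}-1)\leq \kappa$. Now (\ref{EquationInverseg}) gives $v(P(y_{k+j+1}))\geq 6\kappa -2\kappa$. Hence $v(y_{k+j+1}-\epsilon _{j+1})\geq 4\kappa /3>\kappa$ for some sign $\epsilon _{j+1}$, and this completes the induction. The values of $v(x_n-i)$ follow from (\ref{EquationWalk}). The distribution of the signs is given by Proposition \ref{PropositionBasic} c).

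ii) Here $x_k$, $x_k-1$ and $y_k$ are units. So $v(y_{k+1})=v(x_{k+1})=-6\kappa /5$, which is the claim for $j=1$. Assume the claim for $j$. Then $v(1/x_n)=\nu _j\kappa >\kappa$, so $v(t_{n+1})=\kappa$. Also $x_n/(x_n-1)$ is a unit, so
$$v(y_{n+1})=-(\nu _j+6)\kappa /5=-\nu _{j+1}\kappa .$$
Since $\nu _{j+1}>\nu _j$, the element $x_{n+1}$ has the same valuation.

iii) Here $x_k$, $y_k$ and $t_{k+1}$ are units, so $v(y_{k+1})=v(x_{k+1})=-2\kappa /5$. Assume the claim for $j$. Then $t_{n+1}$ and $x_n/(x_n-1)$ are units. Hence $v(y_{n+1})=v(y_n)/5>v(x_n)$, and $v(x_{n+1})=v(x_n)$.

iv) If $v(t_n)=v(x_n)=-1$ and $v(y_n)\geq -1$, then $v(t_{n+1})=-1$ and $v(P(y_{n+1}))\geq 5$. So $y_{n+1}$ is a unit and $v(x_{n+1})=-1$. The claim follows by induction, starting from $n=0$.
\end{proof}

\textit{Proof of Theorem \ref{TheoremExample}}: Put $X_n=h(x_n)=h(x_n-1)$. At a place of $K_n$ that is not covered by Proposition \ref{PropositionOrbitsg}, with $n\geq 1$, the vector $\xi _n$ is integral and $t_n$ is a unit. Among these places, $x_n$ vanishes exactly on $\mathcal{A}_n$ and $x_n-1$ vanishes exactly on $\mathcal{C}_n$. We count the poles of $x_n$, and we apply Proposition \ref{PropositionBasic} a) to $x_n$, $x_n-1$ and $t_n$. This gives
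\begin{eqnarray*}
X_n&=&1+\sum _{k<n}\Big (\nu _{n-k}b_k+\frac{2}{5}c_k\Big ),\\
X_n&=&\sum _{k\leq n}a_k\Prob (S_{n-k}=0),\\
X_n&=&c_n+\sum _{k<n}a_k\Prob (S_{n-k}=1),\\
\sum _{k<n}b_k&=&1+\sum _{k<n}a_k.
\end{eqnarray*}
The first three equations also hold for $n=0$, since $X_0=a_0=c_0=1$.

Let $X(z)$, $a(z)$, $b(z)$, $c(z)$ be the generating series of these sequences, and put
$$\nu (z)=\sum _{j\geq 1}\nu _jz^j=\frac{6z}{(1-z)(5-z)},\quad R(z)=\sqrt{1-\tfrac{24}{25}z^2},\quad U(z)=\frac{5(1-R(z))}{4z}.$$
The classical formulas for the simple random walk (see \cite{Feller}, Chapter XI) are
$$\sum _j\Prob (S_j=0)z^j=1/R,\qquad \sum _j\Prob (S_j=1)z^j=U/R.$$
So the last three equations say that $a=RX$, $c=(1-U)X$ and $b=1+a$. Substituting in the first one, we obtain
\begin{equation}
(1-E(z))X(z)=\frac{1}{1-z}+\nu (z),\qquad E(z)=\frac{6zR(z)}{(1-z)(5-z)}+\frac{4z-5+5R(z)}{10(1-z)}.
\label{EquationSeriesg}\end{equation}
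We have $R(2/5)=23/25$, and so $E(2/5)=\frac{4}{5}+\frac{1}{5}=1$. The functions $zR$ and $4z-5+5R$ vanish at $0$ and are strictly increasing on $[0,2/5]$. Hence $E<1$ on $[0,2/5)$. By (\ref{EquationSeriesg}), $X(z)$ extends meromorphically to the unit disc, is regular on $[0,2/5)$, and has a pole at $2/5$. By Pringsheim's theorem its radius of convergence is $2/5$.

Proposition \ref{PropositionOrbitsg} also gives $h(y_n)\leq X_n$ and $h(t_n)=1+\sum _{k<n}a_k\leq 1+\sum _{k<n}X_k$. Therefore $\limsup h(\xi _n)^{1/n}=5/2$, and Proposition \ref{PropositionBasic} b) yields $\lambda _2(g)=25/2$.

Finally, the degree of a rational function is subadditive under sums and products. Suppose that the components of $g^n$ have degrees at most $(D,7D,D)$. By (\ref{EquationMapg}), those of $g^{n+1}$ have degrees at most $(8D,57D,9D)$, hence at most $9(D,7D,D)$. So $\lambda _1(g)\leq 9$. \qed

\begin{remark}
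The first step of the recursion can be checked by hand. We have $b_0=2$ and $c_0=1$, so $5X_1=5+12+2=19$. This is the degree of the image under $g$ of a general plane $\{x=\alpha \}$, whose equation is $P(\alpha -x)(xt+1)^6(x-1)^2=yx^8$.
\end{remark}

\section{Construction of the map $f$}

We now replace the simple random walk by a more general one. Fix $d\geq 2$.

A) A \emph{walk with $d$ letters} consists of a finite set $Q$ of states, an initial state $q_*\in Q$, and two functions
$$\delta :Q\times \{1,\ldots ,d\}\rightarrow Q,\qquad \epsilon :Q\times \{1,\ldots ,d\}\rightarrow \{-1,0,1\}.$$
A sequence of letters $j_1,j_2,\ldots$ determines states $q_n$ and levels $\ell _n$ by
$$(q_0,\ell _0)=(q_*,1),\qquad q_n=\delta (q_{n-1},j_n),\qquad \ell _n=\ell _{n-1}+\epsilon (q_{n-1},j_n).$$
Let $\tau \in \{1,2,\ldots ,\infty \}$ be the first $n$ with $\ell _n=0$. Taking the letters independent and uniformly distributed, we put
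$$\Pi (z)=\sum _{n\geq 1}\Prob (\tau =n)z^n.$$

B) Next we express the event $\tau \leq n$ by a polynomial equation. Let $W$ be the vector space with basis $e$ and $e_q$ ($q\in Q$). Let $T(u)$ be the coefficient of $e$ in $u\in W$. For each letter $j$ define a linear map $M_j$ of $W$ by
$$M_je_q=e_{\delta (q,j)}+\epsilon (q,j)e,\qquad M_je=e.$$
By Lagrange interpolation there is a matrix $M(y)$, with entries in $\mathbb{Q}[y]$ of degree at most $d-1$, such that $M(j)=M_j$ for $1\leq j\leq d$. Put
$$\Phi (y,u)=T(u)\,M(y)u,\qquad u_*=e_{q_*}+e.$$

\begin{lemma}
Let $U_0=u_*$ and $U_n=\Phi (j_n,U_{n-1})$. Then $T(U_n)=0$ if and only if $\tau \leq n$.
\label{LemmaTest}\end{lemma}
\begin{proof}
By induction, $U_n=\gamma _n(e_{q_n}+\ell _ne)$, where $\gamma _0=1$ and $\gamma _{n+1}=\gamma _n^2\ell _n$. So $T(U_n)=\gamma _n\ell _n$ vanishes exactly when one of $\ell _0,\ldots ,\ell _n$ does.
\end{proof}

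C) Finally, let $N=2|Q|+5$ and $P(Y)=(Y-1)(Y-2)\cdots (Y-d)$. Write
$$\xi _n=(s_{n-1},s_n,y_n,u_{n-1},u_n)$$
for a point of $\mathbb{C}^3\times W\times W=\mathbb{C}^N$, and put $\Delta _n=s_n+T(u_{n-1})^2$. Consider the equations
\begin{eqnarray}
s_{n+1}&=&s_n+s_n^8s_{n-1}/\Delta _n,\label{Equations}\\
P(y_{n+1})&=&s_{n+1}y_n,\label{Equationy}\\
u_{n+1}&=&u_*+\frac{s_{n+1}}{s_n}\big (\Phi (y_{n+1},u_n)-u_*\big )+s_{n+1}u_{n-1}.\label{Equationu}
\end{eqnarray}
Given $\xi _{n+1}$, we solve (\ref{Equationy}) for $y_n$, then (\ref{Equationu}) for $u_{n-1}$, and then (\ref{Equations}) for $s_{n-1}$. Each equation is linear in its unknown. This defines a rational map
$$f:\xi _{n+1}\mapsto \xi _n$$
over $\mathbb{Q}$, whose denominators are monomials in $s_n$ and $s_{n+1}$.

Conversely, a generic $\xi _n$ determines $s_{n+1}\neq 0$, which does not involve $y_n$. So (\ref{Equationy}) is an irreducible equation of degree $d$ for $y_{n+1}$, and each of its roots determines $u_{n+1}$. Hence $f$ is dominant of topological degree $d$. In the notation of Section 2, we have $K_{n+1}=K_n(y_{n+1})$, and both $\Delta _n$ and $s_{n+1}$ belong to $K_n$.

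\section{A formula for $\lambda _{N-1}(f)$}

Denote the coordinates of $\mathbb{C}^N$ by $(s',s,y,u',u)$, and let $\Delta =s+T(u')^2$. We use the three irreducible hypersurfaces
$$\Sigma =\{s=0\},\qquad A=\{\Delta +s^7s'=0\},\qquad C=\{\Delta =0\}.$$
Suppose that $v$ lies on some other hypersurface at time $k$. Then $s_k$, $\Delta _k$ and $s_{k+1}$ are units, and $\xi _{k+1}$ is integral. By Lemma \ref{LemmaHypersurface}, $v$ lies on a hypersurface at time $k+1$, and this hypersurface is not $\Sigma$. So if $v$ is not at infinity and does not lie on $\Sigma$ at time $0$, it keeps lying on hypersurfaces other than $\Sigma$ until it first reaches $A$ or $C$.

Let $\mathcal{A}_k$ and $\mathcal{C}_k$ be the sets of places of $K_k$ for which this first happens at time $k$, on $A$ and on $C$ respectively. Put $\kappa (v)=v(s_{k+1})$ on $\mathcal{A}_k$ and $\kappa (v)=v(\Delta _k)$ on $\mathcal{C}_k$. Let $a_k$ and $c_k$ be the sums of $m(v)\kappa (v)$ over these two sets.

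The places that reach $A$ are trapped in $\Sigma$, where they perform the walk.

\begin{proposition}
Let $v$ be a place of $K_n$.

i) Suppose that $v$ extends a place of $\mathcal{A}_k$, where $k<n$. Then $\xi _n$ is integral and $v(s_n)=v(s_{n+1})=\kappa$. The residues of $y_{k+2},\ldots ,y_n$ are letters $j_1,\ldots ,j_{n-k-1}$. They are independent and uniformly distributed when the extensions of the given place are weighted by their masses. For the walk driven by these letters,
$$v(\Delta _n)=\kappa \ \mbox{ if }\tau \leq n-k-2,\qquad v(\Delta _n)=0\ \mbox{ otherwise}.$$

ii) Suppose that $v$ lies on $\Sigma$ at time $0$. Then $\xi _n$ is integral, $v(s_n)=v(s_{n+1})=1$, and $v(\Delta _n)\in \{0,1\}$.
\label{PropositionTrapped}\end{proposition}
\begin{proof}
i) Write $\varphi \equiv \psi$ when $v(\varphi -\psi )\geq \kappa$. We prove the claims by induction on $n$, together with the congruence $u_n\equiv U_{n-k-1}$.

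Since $v$ lies on $A$ at time $k$, the vector $\xi _k$ is integral, and $s_k$ and $T(u_k)$ are units. We have $v(s_{k+1})=\kappa$. So $y_{k+1}$ is integral, $\Delta _{k+1}$ is a unit, and (\ref{Equationu}) gives $u_{k+1}\equiv u_*$.

Now suppose that $\xi _n$ is integral, $v(s_n)=\kappa$, $v(\Delta _n)\leq \kappa$ and $u_n\equiv U_{n-k-1}$. Then
$$s_{n+1}/s_n=1+s_n^7s_{n-1}/\Delta _n\equiv 1,$$
so $v(s_{n+1})=\kappa$. By (\ref{Equationy}), $P(y_{n+1})\equiv 0$. As $P$ has simple roots, $y_{n+1}\equiv j_{n-k}$ for some letter $j_{n-k}$. Each letter receives the same mass, by Proposition \ref{PropositionBasic} c). Then (\ref{Equationu}) gives $u_{n+1}\equiv \Phi (j_{n-k},u_n)\equiv U_{n-k}$.

If the constant $T(U_{n-k-1})$ is non-zero, then $\Delta _{n+1}=s_{n+1}+T(u_n)^2$ is a unit. If it is zero, then $v(T(u_n)^2)\geq 2\kappa$, so $v(\Delta _{n+1})=\kappa$. By Lemma \ref{LemmaTest}, the second case occurs exactly when $\tau \leq n-k-1$.

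ii) Here $\xi _0$ is integral, $v(s_0)=1$ and $v(\Delta _0)=0$. As in i), if $\xi _n$ is integral, $v(s_n)=1$ and $v(\Delta _n)\leq 1$, then $v(s_{n+1})=1$ and $\xi _{n+1}$ is integral. Each extension is unramified by Proposition \ref{PropositionBasic} c), so $v$ takes integer values. Hence $v(T(u_n)^2)$ is either $0$ or at least $2$, and $v(\Delta _{n+1})\in \{0,1\}$.
\end{proof}

At the places where $\xi _n$ has a pole, we do not determine the orders of $u_n$. It is enough to know that they are too small to affect $\Delta _n$.

\begin{proposition}
Let $v$ be a place of $K_n$, where $n\geq 1$. Suppose that $v$ is at infinity, or extends a place of $\mathcal{C}_k$ with $k<n$. Put $p_i=-v(s_i)$. Then $p_n>0$, $p_{n-1}\geq 0$, and
$$v(\Delta _n)=-p_n,\qquad p_{n+1}=7p_n+p_{n-1},\qquad \pol _v(\xi _n)\leq 3p_n.$$
\label{PropositionPoles}\end{proposition}
\begin{proof}
Consider the conditions
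\begin{equation}
\begin{gathered}
p_n>0,\qquad p_n\geq 7p_{n-1}\geq 0,\\
\pol _v(y_{n-1})\leq p_{n-1},\qquad \pol _v(u_{n-2},u_{n-1})\leq 3p_{n-1}.
\end{gathered}
\label{EquationDomination}\end{equation}
If $v$ extends a place of $\mathcal{C}_k$, then $\xi _k$ is integral and $s_{k-1}$, $s_k$ are units. So $p_k=0$ and $p_{k+1}=\kappa$, and (\ref{EquationDomination}) holds for $n=k+1$. If $v$ is at infinity, then all coordinates of $\xi _0$ have simple poles and $v(\Delta _0)=-2$. So $p_0=1$ and $p_1=7$, and (\ref{EquationDomination}) holds for $n=1$.

Assume (\ref{EquationDomination}) for some $n$. By (\ref{Equationy}),
$$\pol _v(y_n)\leq (p_n+p_{n-1})/d\leq p_n.$$
The map $\Phi$ has degree less than $d$ in $y$ and degree $2$ in $u$. So $\pol _v\Phi (y_n,u_{n-1})\leq p_n+7p_{n-1}$, and (\ref{Equationu}) gives
$$\pol _v(u_n)\leq \max \{2p_n+6p_{n-1},\ p_n+3p_{n-1}\}\leq 3p_n.$$
Next, $\pol _v(T(u_{n-1})^2)\leq 6p_{n-1}<p_n$, so $v(\Delta _n)=-p_n$. The second term on the right of (\ref{Equations}) therefore has a pole of order $7p_n+p_{n-1}>p_n$. Hence $p_{n+1}=7p_n+p_{n-1}$. This proves the claims for $n$, and also (\ref{EquationDomination}) for $n+1$.
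\end{proof}

\begin{theorem}
The function $F(z)=1-8z-z^2+z^2\Pi (z)$ has exactly one zero $\rho$ in $(0,1/7]$, and $\lambda _{N-1}(f)=d/\rho$.
\label{TheoremFormula}\end{theorem}
\begin{proof}
Put $D_n=h(s_n)$, and let $n\geq 1$. Consider first the places of $K_n$ that are not covered by Propositions \ref{PropositionTrapped} and \ref{PropositionPoles}. At such a place $\xi _n$ is integral and $s_n$ is a unit. Among these places, those of $\mathcal{C}_n$ are the only zeros of $\Delta _n$ and the only poles of $s_{n+1}$, and the order is $\kappa$ in both cases.

Hence all poles of $\xi _n$ are among the places of Proposition \ref{PropositionPoles}, and
\begin{equation}
D_n\leq h(\xi _n)\leq 3D_n.
\label{EquationHeight}\end{equation}
Counting the poles of $s_{n+1}$, we get
\begin{equation}
D_{n+1}=7D_n+D_{n-1}+c_n.
\label{EquationPoleCount}\end{equation}
Applying Proposition \ref{PropositionBasic} a) to $s_n$ and to $\Delta _n$, we get
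\begin{equation}
D_n=1+\sum _{k<n}a_k,\qquad D_n=c_n+\sum _{k<n}a_k\Prob (\tau \leq n-k-2)+r_n.
\label{EquationZeroCount}\end{equation}
Here the terms $1$ and $r_n\in [0,1]$ come from the places that lie on $\Sigma$ at time $0$, whose total mass is $1$. The first equation also holds for $n=0$, and it shows that
$$\sum _{k<n}a_k\Prob (\tau \leq n-k-2)=\sum _{i=1}^{n-1}\Prob (\tau =i)(D_{n-1-i}-1).$$
Eliminating $c_n$ from (\ref{EquationPoleCount}) and (\ref{EquationZeroCount}), we obtain
$$D_{n+1}=8D_n+D_{n-1}-\sum _{i=1}^{n-1}\Prob (\tau =i)D_{n-1-i}+O(1).$$
Put $D(z)=\sum D_nz^n$. The last equation says that the series $F(z)D(z)$ has bounded coefficients. So this series is holomorphic in the unit disc, as is $F$.

The sequence $D_n$ is positive and non-decreasing, and $0\leq c_n\leq D_n$. So (\ref{EquationPoleCount}) gives $7D_n\leq D_{n+1}\leq 9D_n$, and the radius of convergence $\rho$ of $D(z)$ lies in $[1/9,1/7]$. By Pringsheim's theorem $D$ is singular at $\rho$, which forces $F(\rho )=0$. On $[0,1/7]$ we have $(z^2\Pi (z))'\leq 1$, so $F$ is strictly decreasing and has no other zero there. Finally, (\ref{EquationHeight}) and Proposition \ref{PropositionBasic} b) give $\lambda _{N-1}(f)=d/\rho$.
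\end{proof}

\section{The choice of the walk}

It remains to find a walk for which $\Pi (d/\beta )$ takes a prescribed value. Its states will be elements of the field $L=\mathbb{Q}(\beta )\subset \mathbb{R}$. Multiplication by $\beta$ may enlarge denominators and conjugates. The auxiliary number $\theta$ in the next lemma absorbs this growth, so that finitely many states suffice.

\begin{lemma}
Let $\beta \geq 100$ be a real algebraic number, let $d\geq \beta /10+13$ be an integer, and let $q_*\in L\cap (0,1/10]$. Then there are $\theta \in L\cap (0,1/10]$ and a finite set $Q\subset L\cap [0,1/10]$, containing $0$, $\theta$ and $q_*$, with the following property. For every $q\in Q$, the number $\beta q$ is a sum of exactly $d$ terms, each of which belongs to $\{1\}\cup Q\cup \theta Q$.
\label{LemmaStates}\end{lemma}
\begin{proof}
Let $\mathcal{O}$ be the ring of integers of $L$. Below, $\sigma$ runs over the embeddings $L\rightarrow \mathbb{C}$ other than the inclusion; there are none if $\beta$ is rational. By the weak approximation theorem we can choose $\theta \in L$ such that:

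1) $0<\theta \leq 1/10$;

2) $|\sigma \theta |\geq 2|\sigma \beta |$ for all $\sigma$;

3) $\ord _{\mathfrak{p}}\theta \leq \ord _{\mathfrak{p}}\beta$ for the finitely many primes $\mathfrak{p}$ of $\mathcal{O}$ with $\ord _{\mathfrak{p}}\beta <0$.

By 3), $\beta$ belongs to the fractional ideal $\mathcal{O}+\theta \mathcal{O}$.

Put $\eta =\min \{q_*,\theta ,10^{-3}\}$. Fix $R\geq \beta$ such that $R\geq |\sigma \theta |$ and $R\geq |\sigma q_*|$ for all $\sigma$. On $L\otimes \mathbb{R}$ we use the maximum of the absolute values at all embeddings, including the inclusion. For a positive integer $b$, consider the lattices
$$\Lambda =b^{-1}\mathcal{O},\qquad \Lambda '=\Lambda \cap \theta ^{-1}\Lambda =b^{-1}(\mathcal{O}\cap \theta ^{-1}\mathcal{O}).$$
We choose $b$ so that $\theta ,q_*\in \Lambda$, and so that every point of $L\otimes \mathbb{R}$ is within $\eta /11$ of $\Lambda '$. Define
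$$Q=\{0\}\cup \{q\in \Lambda :\ \eta \leq q\leq 1/10,\ |\sigma q|\leq R\mbox{ for all }\sigma \}.$$
This is a bounded subset of a lattice, so it is finite. It contains $\theta$ and $q_*$. For $q=0$ we take all $d$ terms equal to $0$. Now let $q\in Q$ be non-zero.

Since $\beta q\in \Lambda +\theta \Lambda$, the elements $q'\in \Lambda$ with $\beta q-\theta q'\in \Lambda$ form a coset of $\Lambda '$. So we can choose such a $q'$ with
$$|q'-2\eta |\leq \eta /11,\qquad |\sigma q'-\sigma (\beta q/\theta )|\leq \eta /11\ \mbox{ for all }\sigma .$$
By 2), $|\sigma q'|\leq R/2+\eta \leq R$, and so $q'\in Q$. The element $x=\beta q-\theta q'$ of $\Lambda$ satisfies
$$99\eta \leq x\leq \beta /10,\qquad |\sigma x|\leq \eta |\sigma \theta |\leq R.$$

Let $k=\max \{0,\lfloor x-1/10\rfloor \}$. Then $k\leq \beta /10$ and $99\eta \leq x-k<11/10$. So $r=(x-k)/12$ satisfies
$$8\eta \leq r\leq 0.092,\qquad |\sigma r|\leq R/6.$$
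Choose $r_1\in \Lambda$ within $\eta /11$ of $r$, and put $r_2=x-k-11r_1\in \Lambda$. Both $r_1$ and $r_2$ are within $\eta$ of $r$, so they belong to $Q$. We have obtained
$$\beta q=k\cdot 1+11r_1+r_2+\theta q',$$
a sum of $k+13\leq d$ terms of the required form. We complete it with zeros.
\end{proof}

\begin{lemma}
In the situation of Lemma \ref{LemmaStates}, assume also that $d<\beta$. Then there is a walk with $d$ letters such that $\Pi (d/\beta )=q_*$.
\label{LemmaValue}\end{lemma}
\begin{proof}
We take $Q$ as the set of states and $q_*$ as the initial state. For each $q\in Q$, fix an expression of $\beta q$ as in Lemma \ref{LemmaStates}, and number its terms from $1$ to $d$. Define the pair $(\delta (q,j),\epsilon (q,j))$ to be
$$(\theta ,-1),\qquad (q',0),\qquad (q',1),$$
according as the $j$-th term is written as $1$, as $q'\in Q$, or as $\theta q'\in \theta Q$. Then
$$\beta q=\sum _{j=1}^d\delta (q,j)\,\theta ^{\epsilon (q,j)}.$$
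Put $\lambda =\beta /d>1$ and $V_n=q_n\theta ^{\ell _n-1}$. By the last equation, the average of $V_{n+1}$ over the letter $j_{n+1}$ is $\lambda V_n$. Hence the expectation of $\lambda ^{-\min (n,\tau )}V_{\min (n,\tau )}$ does not depend on $n$, and it equals $V_0=q_*$.

If $\tau$ is finite, the step at time $\tau$ is downward. So $q_{\tau}=\theta$, $\ell _{\tau}=0$ and $V_{\tau}=1$. For $n<\tau$ we have $\ell _n\geq 1$, so $0\leq V_n\leq 1$. Therefore
$$0\leq q_*-\sum _{i=1}^n\Prob (\tau =i)\lambda ^{-i}\leq \lambda ^{-n},$$
and the lemma follows by letting $n\rightarrow \infty$.
\end{proof}

\textit{Proof of Theorem \ref{TheoremMain}}: Let $\omega =4+\sqrt{17}=8.123\ldots$, and put
$$d=\lfloor \beta /\omega \rfloor +1,\qquad \lambda =\beta /d,\qquad q_*=1+8\lambda -\lambda ^2\in \mathbb{Q}(\beta ).$$
Since $\beta \geq 6000$, we have $d\geq 739$ and $d\geq \beta /10+13$. Also $0<\omega -\lambda \leq \omega /d$, so $\lambda >8$ and
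$$0<q_*=(\omega -\lambda )(\lambda -4+\sqrt{17})\leq \frac{2\sqrt{17}\,\omega}{739}<\frac{1}{10}.$$
By Lemma \ref{LemmaValue} there is a walk with $d$ letters such that $\Pi (1/\lambda )=q_*$. Let $f$ be the map attached to this walk in Section 4. It is dominant and defined over $\mathbb{Q}$. The function $F$ of Theorem \ref{TheoremFormula} satisfies
$$\lambda ^2F(1/\lambda )=\lambda ^2-8\lambda -1+q_*=0.$$
As $1/\lambda$ lies in $(0,1/7]$, that theorem gives $\lambda _{N-1}(f)=d\lambda =\beta$. \qed

\end{document}
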